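\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{{\rm d}}
\newcommand{\bsB}{{\boldsymbol B}}
\newcommand{\bsC}{{\boldsymbol C}}

\begin{document}

\title[Gamma and Gaussian shapes of emerging condensates]
{Gamma and Gaussian shapes of emerging condensates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\small {\bf Abstract.}
We study the effective models of condensation of Betz, Dereich and
M\"orters without their power law assumptions on the source term and the
initial condition. For arbitrary measures, we show that the condensate has a
limit on the scale $1/t$ if and only if a certain function is regularly
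varying, and that the limit is then a Gamma law. Under mild regularity, the
only other shape that any centring and scaling can produce is Gaussian. We
also approximate the condensate in total variation, whether or not it has a
limiting shape, under a doubly exponential condition whose exponent is sharp.
This yields a Gaussian travelling wave for smooth sources with thin tails,
such as $\exp(-x^{-\theta})$.}

\vspace{4mm}\noindent
{\footnotesize {\it Keywords:} Condensation, kinetic equation, selection,
mutation, regular variation, Gumbel type, travelling wave.}

\vspace{1mm}\noindent
{\footnotesize {\it 2020 Math.\ Subj.\ Class.:} 35B40 (primary); 45K05;
82C26; 82C40; 92D15.}
\end{quote}

\section{Motivation and background}

In several models of population genetics and of quantum gases, the
distribution $p_t$ of a scalar quantity converges as $t\to\infty$ to a measure
$\rho\delta_0+q$ with an atom. The atom, or \emph{condensate}, consists of
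the individuals of optimal fitness or the particles of least energy, and $q$
is the \emph{bulk}. At a large finite time the condensate is typically a
narrow peak near the origin. We ask where this peak sits, how wide it is, and
which shapes it can have.

The first answers concerned particular equations. Escobedo, Mischler and
Vel\'azquez \cite{EMV04} found a Gamma shape in a kinetic equation for
bosons. Dereich and M\"orters \cite{DM13} found it in Kingman's model of
selection and mutation \cite{K78} with a power law mutant distribution, and
conjectured that it is universal. The closest work to ours is that of Betz,
Dereich and M\"orters \cite{BDM}, on equations of the form
\begin{equation}\label{main}
\partial_tp_t(\dd x)=\bsB[p_t](x)\,p_t(\dd x)+\bsC[p_t](x)\,\nu(\dd x).
\end{equation}
Their main theorem gives a Gamma shape on the scale $1/t$ when
$\nu(\dd x)=x^\alpha\dd x$ and $p_0$ has a density asymptotic to a multiple of
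$x^{\alpha_0}$. For a variant of Kingman's model with general data, Cloez and
Gabriel \cite{CG} later proved that the atom forms in Ces\`aro mean, without
describing its shape.

Thinner tails are expected to behave differently. Dereich, Mailler and
M\"orters \cite{DMM} ask for the shape of the condensate in a branching model
when the fitness distribution has a tail like $\exp(-x^{-\theta})$ at distance
$x$ from its maximum. Park, Krug and M\"orters \cite{PKM} conjecture, for
bounded fitness distributions of Gumbel type, a Gaussian wave whose width is
of smaller order than its distance from the maximum. Gaussian waves
travelling to infinity were found for unbounded fitness in \cite{PK08,PKM}.

We improve the theorem of \cite{BDM} in three ways. First, we replace its
power laws by a necessary and sufficient condition, valid for arbitrary $p_0$
and $\nu$ (Theorem~\ref{T1}). Second, we show that there is exactly one other
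possible shape, the Gaussian, and that it occurs for smooth thin tails
(Theorems~\ref{T2} and~\ref{T4}). For such tails this proves the deterministic
counterpart of the conjecture in \cite{PKM}. We do not treat the random
empirical distribution, to which that conjecture itself refers. Third, we
describe the condensate in total variation even when no limiting shape exists
(Theorem~\ref{T3}).

If $\nu=0$ and $\bsB[p]$ is affine in $x$, the normalised solution moves along
an exponential family. The Gamma--Gaussian alternative for exponential
families is due to Balkema, Kl\"uppelberg and Resnick \cite{BKR99}, and our
smoothness condition for Gaussian limits is modelled on \cite{BKR93}. Smerlak
and Youssef \cite{SY} obtained these two shapes for selection without
mutation. Our task is to control the source term. It acts at all times, may
supply the entire condensate, and is coupled to it through coefficients for
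which no rate of convergence is assumed.

\section{Assumptions and main results}

Let $\nu$ be a locally finite measure on $[0,\infty)$, and let $\bsB$ and
$\bsC$ map finite measures to continuous functions. Let $(p_t)$ be a family
of finite nonnegative measures solving \eqref{main} in time-integrated form.
We write $b_t=\bsB[p_t]$ and $c_t=\bsC[p_t]$, and suppose that these are
measurable and locally bounded in $(t,x)$, with $c_t\ge0$. The following
assumptions are in force throughout.
\begin{itemize}
\item[(A1)] $p_t\to p_\infty=\rho\delta_0+q$ weakly, where $\rho>0$,
$q\{0\}=0$ and $b_\infty p_\infty+c_\infty\nu=0$.
\item[(A2)] For some $\delta>0$, we have
$\|b_t-b_\infty\|_{C^1[0,\delta]}\to0$ and
$\|c_t-c_\infty\|_{C[0,\delta]}\to0$.
\item[(A3)] $c_\infty(0)>0$, and $b_\infty(x)/x\to-\gamma\in(-\infty,0)$ as
$x\downarrow0$.
\end{itemize}
In the language of \cite{BDM}, (A1) and (A2) express regular convergence to a
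stationary limit. For $\nu=x^\alpha\dd x$, (A3) restates the two conditions
imposed there on that limit. On scales other than $1/t$ we also need
\begin{itemize}
\item[(A4)] $b_\infty\in C^1[0,\delta]$.
\end{itemize}

We take $\delta\le1$ sufficiently small, restrict all measures to
$[0,\delta]$, and write $\|\cdot\|$ for the total variation norm. Put
\[
G_{s,t}(x)=\exp\int_s^tb_u(x)\,\dd u,\qquad V_t=\frac1{G_{0,t}(0)},\qquad
A_t=\int_0^tV_sc_s(0)\,\dd s,
\]
and
\[
F(t)=p_0[0,1/t]+A_t\,\nu[0,1/t].
\]
The weight $A_t$ depends on the solution, but its order does not:
Lemma~\ref{L1} gives $A_t\asymp1+\int_0^tp_0[0,1/s]\,\dd s$. In particular,
$A_t$ increases to a finite limit $A$ exactly when
$\int p_0(\dd x)/x<\infty$.

Let $\pi_t$ be the image of $p_t$ under $x\mapsto tx$. Let
$\Gamma_{\kappa,\gamma}$ be the Gamma law with shape $\kappa$ and rate
$\gamma$, with the convention $\Gamma_{0,\gamma}=\delta_0$.

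\begin{theorem}\label{T1}
The measures $\pi_t$ converge vaguely on $[0,\infty)$ to a nonzero measure if
and only if $F$ is regularly varying at infinity. In that case $F$ has index
$-\kappa\le0$, and
\[
\pi_t\to\rho\,\Gamma_{\kappa,\gamma},\qquad
V_t\sim\frac{\Gamma(1+\kappa)}{\rho\,\gamma^\kappa}\,F(t).
\]
\end{theorem}

For the equations of \cite{BDM}, the criterion involves only the data.

\begin{corollary}\label{C1}
(i) Let $\nu[0,x]$ be regularly varying at $0$ with index $1+\alpha>1$, and
let $p_0$ be arbitrary. Then $\pi_t$ has a nonzero vague limit if and only if
$(p_0+\nu)[0,x]$ is regularly varying at $0$. If its index is $\kappa$, the
limit is $\rho\Gamma_{\kappa,\gamma}$.

(ii) Let $\nu=x^\alpha\dd x$, and let $p_0$ have a density
$(\eta_0+o(1))x^{\alpha_0}$ as $x\to0$, where $0<\alpha_0\le\alpha$, and
$\eta_0>0$ if $\alpha_0<\alpha$. Then, locally uniformly in $z\ge0$,
\[
\tfrac1t\,p_t(\tfrac zt)\to
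\frac{\rho\,\gamma^{1+\alpha_0}}{\Gamma(1+\alpha_0)}\,z^{\alpha_0}e^{-\gamma z}.
\]
\end{corollary}

Part (ii) recovers the main theorem of \cite{BDM}, with the limit normalised
to have mass $\rho$. Initial densities of smaller order than $x^\alpha$
correspond to $\alpha_0=\alpha$, $\eta_0=0$. The condition $c_t\ge0$ costs
nothing here: it holds on $[0,\delta]$ for large $t$, and the hypothesis on
$p_0$ survives restarting the equation at a later time.

To discuss other scales, define the \emph{emerging condensate}
$d_t=(p_t-q)/\rho$. By (A1) and Lemma~\ref{L1}(a), it is within $o(1)$ of a
probability measure in total variation, and it converges weakly to $\delta_0$.

\medskip\noindent
{\bf Definition:} The condensate \emph{has shape $P$} if $P$ is a probability
measure on $\mathbb R$ other than a point mass and, for some
$x_t\in\mathbb R$ and $\sigma_t>0$, the image of $d_t$ under
$x\mapsto(x-x_t)/\sigma_t$ converges weakly to $P$.

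\begin{theorem}\label{T2}
Assume (A4), and let $\nu$ have a density that tends to zero at the origin.
Let $p_0$ be arbitrary. If the condensate has shape $P$, then either $P$ is
Gaussian, or $P$ is a translated Gamma law and the equivalent conditions of
Theorem~\ref{T1} hold with $\kappa>0$.
\end{theorem}

Thus a non-Gaussian shape forces the scale $1/t$. Our next result does not
require a shape to exist. Let
\[
y(t)=\min\{x\ge1/t:\ (p_0+\nu)[0,x]\ge e^{-tx}\}.
\]
By (A1), $p_0+\nu$ charges every neighbourhood of $0$, so $y(t)$ decreases to
zero. Consider the following condition.
\begin{itemize}
\item[(H)] $\nu(\dd x)\le\omega(x)\,\dd x$ for a bounded nondecreasing
function $\omega$ on $[0,\infty)$ such that
$\int_1^\infty\omega(Ky(t))\,\dd t/t<\infty$ for all $K>0$.
\end{itemize}
For example, (H) holds if, for some $0<\alpha'<\alpha$ and all small $x$,
\begin{equation}\label{dexp}
\nu(\dd x)\le Cx^\alpha\,\dd x
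\qquad\text{and}\qquad
(p_0+\nu)[0,x]\ge\exp\big(-\exp(x^{-\alpha'})\big).
\end{equation}
Indeed, then $y(t)\le(\frac12\log t)^{-1/\alpha'}$ for large $t$. In
particular, (H) holds for $\nu=x^\alpha\dd x$ and every $p_0$.

\begin{theorem}\label{T3}
Assume (A4) and (H). Then there is a function $a>0$ such that $\mu=p_0+a\nu$
is a finite measure and
\begin{equation}\label{profile}
\lim_{t\to\infty}\big\|p_t-q-G_{0,t}\,\mu\big\|=0.
\end{equation}
If also $p_0(\dd x)\le C\omega(x)\,\dd x$, then $A<\infty$ and
\eqref{profile} holds with $\mu=p_0+A\nu$.
\end{theorem}

The condensate therefore evolves as if there were no source and the initial
condition were $\mu$. The double exponential in \eqref{dexp} is the true
threshold: by Proposition~\ref{sharp}, the theorem becomes false if
$x^{-\alpha'}$ is replaced by a large multiple of $x^{-\alpha}$.

For the Gaussian case, let $g\in C^3(0,\delta]$ with $g''>0$, and put
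$\sigma=(g'')^{-1/2}$. We assume that, as $x\downarrow0$,
\begin{equation}\label{gcond}
g\to\infty,\qquad\sigma'\to0,\qquad g'/g''\to0,\qquad
g(x)\le\exp(x^{-N})\ \text{ for some }N>0.
\end{equation}
Examples are $g(x)=(\log\frac1x)^{1+\theta}$, $x^{-\theta}$ and
$\exp(x^{-\theta})$, for any $\theta>0$.

\begin{theorem}\label{T4}
Assume (A4), and let $b_t'$ be Lipschitz on $[0,\delta]$, uniformly for large
$t$. Let $p_0$ and $\nu$ have densities $(r_0+o(1))e^{-g(x)}$ and
$(r_1+o(1))e^{-g(x)}$ as $x\downarrow0$, where $g$ satisfies \eqref{gcond},
$r_0,r_1\ge0$ and $r_0+r_1>0$. Then there are $x_t\to0$ with
\[
-g'(x_t)\sim\gamma t,\qquad\sigma_t:=\sigma(x_t)=o(x_t),\qquad
t\sigma_t\to\infty,
\]
such that the image of $d_t$ under $x\mapsto(x-x_t)/\sigma_t$ converges to
the standard normal law in total variation.
\end{theorem}

\section{Examples}

\subsection{Selection and mutation}
The continuous time version of Kingman's model used in \cite{BDM} is
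\begin{equation}\label{king}
\partial_tp_t=\Big((1-\beta)\frac{1-x}{w_t}-1\Big)p_t+\beta u,\qquad
w_t=\int(1-x)\,p_t(\dd x).
\end{equation}
Here $1-x$ is the fitness, $\beta\in(0,1)$ is the mutation probability, and
$p_0$ and the mutant distribution $u$ are probability measures on $[0,1)$. We
take $\nu=\beta u$ and $c_t=1$. For this model convergence need not be assumed.

\begin{proposition}\label{conv}
Let $0$ lie in the support of $u$, and let
$\rho:=1-\beta\int u(\dd x)/x>0$. Then (A1)--(A4) hold for every $p_0$, with
$q(\dd x)=\beta u(\dd x)/x$ and $\gamma=1$.
\end{proposition}

Since $b_t$ is affine, the remaining hypotheses of our theorems concern only
$u$ and $p_0$. Suppose for instance that $u$ has a density asymptotic to a
positive multiple of $\exp(-x^{-\theta})$, and that $p_0$ equals $u$ or
vanishes near $0$. Then the condensate is Gaussian, with
\[
x_t\sim(\theta/t)^{1/(1+\theta)},\qquad
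\sigma_t^2\sim\frac{x_t}{(1+\theta)t}.
\]
By \cite[Section 3.1]{BDM}, the normalised expected fitness distribution of
the branching process with selection and mutation in \cite{DMM} solves
\eqref{king} after a time change. For these mutant distributions, the question
in \cite{DMM} is thus answered at the level of expectations.

The same model shows that \eqref{dexp} is sharp.

\begin{proposition}\label{sharp}
For every $\alpha>0$ there are $\beta$, $u=p_0$ as in Proposition~\ref{conv},
and $C<\infty$, such that $u(\dd x)\le Cx^\alpha\dd x$ and
$u[0,x]\ge\exp(-\exp(Cx^{-\alpha}))$ for small $x$, but \eqref{profile} fails
for every finite measure $\mu$.
\end{proposition}

Both propositions are proved in the appendix.

\subsection{Bosons in contact with a bath}
Sections 3.2 and 3.3 of \cite{BDM} treat the model of Escobedo and Mischler
\cite{EM01} with a bounded kernel, and the model of Buffet, de Smedt and
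Pul\'e \cite{BSP}. There (A1)--(A3), with $\nu=x^\alpha\dd x$, are derived
from regularity of the kernels and the convergence theorems of
\cite{EM01,BSP}. That derivation does not use the power law form of $p_0$.
Hence Corollary~\ref{C1} applies to every condensing initial density covered
by those convergence theorems. The condensate has a nonzero limit on the scale
$1/t$ exactly when $x^{1+\alpha}+p_0[0,x]$ is regularly varying at zero.

\section{Proof of the theorems}

As in \cite{BDM}, we regard \eqref{main} as a linear equation with given
coefficients. For $r\le t$, variation of constants gives
\begin{equation}\label{duh}
p_t=G_{r,t}\,p_r+\Big(\int_r^tG_{s,t}\,c_s\,\dd s\Big)\nu.
\end{equation}
Put $\Phi_t(x)=\int_0^t(b_s(0)-b_s(x))\,\dd s$. The case $r=0$ then reads
\begin{equation}\label{duh0}
V_tp_t(\dd x)=e^{-\Phi_t(x)}\big(p_0(\dd x)+A_t(x)\nu(\dd x)\big),\quad
A_t(x)=\int_0^tV_se^{\Phi_s(x)}c_s(x)\,\dd s.
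\end{equation}
Let $\lambda=\gamma/2$. By (A2) and (A3), $b_t(0)\to0$, and for small
$\delta$ there is $T_0$ such that
\[
\lambda x\le b_t(0)-b_t(x)\le2\gamma x,\qquad c_t(x)\ge c_\infty(0)/2
\qquad(t\ge T_0,\ x\le\delta).
\]
Under (A4) we also arrange $\lambda\le-b_t'\le2\gamma$ in this range. The
coefficients are bounded for $t\le T_0$, so for all $s\le t$,
\begin{equation}\label{G}
C^{-1}\frac{V_s}{V_t}e^{-2\gamma(t-s)x}\le G_{s,t}(x)
\le C\frac{V_s}{V_t}e^{-\lambda(t-s)x},
\end{equation}
and under (A4),
\begin{equation}\label{mono}
G_{s,t}(x')\le C\,G_{s,t}(x)\,e^{-\lambda(t-s)(x'-x)}\qquad(x\le x').
\end{equation}
Constants $C$ may change from line to line. They do not depend on time
variables, nor on auxiliary parameters such as $\eps$ and $K$ unless
indicated.

The masses of $p_t$ are bounded. Stationarity gives $\nu\{0\}=0$ and
$q=c_\infty\nu/|b_\infty|$. Hence
\[
I(\eps):=\int_{[0,\eps]}\frac{\nu(\dd x)}x\to0,\qquad\nu[0,\eps]=o(\eps)
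\qquad(\eps\downarrow0).
\]
Let $T_1=T_0+1$, and choose $T_\eps\ge T_1$ such that
$p_t[0,\eps]\ge5\rho/6$ for $t\ge T_\eps$. For such $t$ and all $r\le t$,
\eqref{duh} and \eqref{G} give
\begin{equation}\label{ren}
V_t\le CV_r\int_{[0,\eps]}e^{-\lambda(t-r)x}p_r(\dd x)
+C\int_r^tV_s\int_{[0,\eps]}e^{-\lambda(t-s)x}\nu(\dd x)\,\dd s.
\end{equation}
Using the condensate mass in this way, to absorb the last term for small
$\eps$, is an idea from \cite{BDM}.

\begin{lemma}\label{L1}
(a) On each interval $[\eps,\delta]$ with $\eps>0$, we have $G_{0,t}\to0$
uniformly and $p_t\to q$ in total variation.

(b) $V_t\le CV_r$ for $r\le t$.

(c) For $t\ge r\ge T_1$, we have $A_t\le C(t/r)A_r$, $A_t(x)\ge A_t/C$, and
\[
A_t\asymp\int_0^tV_s\,\dd s\asymp1+\int_0^tp_0[0,1/s]\,\dd s.
\]

(d) For $t\ge T_1$, we have $(p_0+A_t\nu)[0,x]\le Ce^{2\gamma tx}V_t$. In
particular, $F(t)\le CV_t$.
\end{lemma}

\begin{proof}
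(a) Since $b_t(0)\to0$, \eqref{G} gives
$G_{s,t}\le C_\eps e^{-\lambda\eps(t-s)/2}$ on $[\eps,\delta]$. So
$\int_0^tG_{t-s,t}c_{t-s}\,\dd s$ converges boundedly to $c_\infty/|b_\infty|$
there.

(b) For $r\ge T_\eps$, \eqref{ren} gives
$\sup_{[r,t]}V\le CV_r+CI(\eps)\sup_{[r,t]}V$. Fix $\eps$ with
$CI(\eps)\le\frac12$. On $[0,T_\eps]$, $V$ is bounded above and below.

(c) The bounds on $c_s$, together with $\Phi_s\ge-C$, give
$A_t\asymp\int_0^tV_s\,\dd s$ and $A_t(x)\ge A_t/C$. By (b),
$A_t\le A_r+CtV_r$ and $rV_r\le CA_r$, so $A_t\le C(t/r)A_r$. Next,
$p_0[0,1/s]\le CV_s$ by \eqref{duh} and \eqref{G}. For the converse bound,
integrate \eqref{ren} with $r=0$ over time:
\[
\int_0^tV_s\,\dd s\le C_\eps+C\int\min(t,1/x)\,p_0(\dd x)
+CI(\eps)\int_0^tV_s\,\dd s.
\]
The middle integral equals $\int_0^tp_0[0,1/s]\,\dd s$, and the last term can
be absorbed.

(d) Use \eqref{duh0}, (c) and the bounded mass of $p_t$.
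\end{proof}

\subsection{The scale $1/t$}

\begin{proposition}\label{doub}
Suppose that $V_t\le CV_{2t}$ for all $t$. Then every vague limit point of
$\pi_t$ has mass $\rho$, and for each $z>0$,
\begin{equation}\label{local}
\int_{[0,z]}e^{\gamma v}\,\pi_t(\dd v)=\frac{F(t/z)}{V_t}+o(1).
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{L1}(b), $V_s\asymp V_t$ whenever $s\asymp t$. Thus \eqref{duh}
with $r=t/2$ gives
\[
p_t(K/t,\eps]\le Ce^{-\lambda K/2}+CI(\eps).
\]
With (A1), this shows that all limit points of $\pi_t[0,K]$ lie in
$[\rho-Ce^{-\lambda K/2},\rho]$. The first claim follows.

By (A2) and (A3), $\Phi_s(x)=\gamma sx+o(1)$ uniformly in $s\le t$ and
$x\le z/t$. Moreover, $\int_0^tV_s|c_s(x)-c_s(0)|\,\dd s=o(A_t)$ uniformly in
$x\le z/t$. Here we use (A2) for large $s$ and dominated convergence for
bounded $s$. Splitting the integral at $s=\eta t$, we obtain for each
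$\eta\in(0,1)$
\[
|A_t(x)-A_t|\le o(A_t)+C_z\int_0^t\frac stV_s\,\dd s
\le(C_z\eta+o(1))A_t+C_{z,\eta}\,tV_t.
\]
Also $|A_t-A_{t/z}|\le C_ztV_t$. Now $t\nu[0,z/t]\to0$, and
$A_t\nu[0,z/t]\le C_zV_t$ by Lemma~\ref{L1}(d). Therefore
\[
\int_{[0,z/t]}|A_t(x)-A_{t/z}|\,\nu(\dd x)=o(V_t),
\]
and \eqref{local} follows from \eqref{duh0}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Suppose that $\pi_t\to\pi\ne0$, and choose $K$ with $\pi[0,K)>0$. By
\eqref{duh} and \eqref{G},
\[
C\ge p_{2t}[0,\delta]\ge C^{-1}(V_t/V_{2t})\,e^{-2\gamma K}\pi_t[0,K],
\]
so Proposition~\ref{doub} applies. Thus $F(t/z)/V_t$ has a finite positive
limit for all but countably many $z>K$. Consequently $F(lt)/F(t)$ has a finite
positive limit for all $l$ in a set of positive Lebesgue measure. A positive
measurable function with this property is regularly varying
\cite[Theorem 1.4.1]{BGT}.

Conversely, let $F$ be regularly varying with index $-\kappa$. Since
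$F(t)\le CV_t\le C$, we have $\kappa\ge0$. Potter's bound
\cite[Theorem 1.5.6]{BGT} gives $F(s)\le2(t/s)^{\kappa+1}F(t)$ for all
sufficiently large $s\le t$. So for small $\eps$ and $1/t\le x\le\eps$,
Lemma~\ref{L1}(c) yields
\[
(p_0+A_t\nu)[0,x]\le Ctx\,F(1/x)\le C(tx)^{\kappa+2}F(t).
\]
Take $r=0$ in \eqref{ren} and split the time integral at $t/2$. This gives
\[
V_t\le C\int_{[0,\eps]}e^{-\lambda tx/2}(p_0+A_t\nu)(\dd x)+CI(\eps)V_{t/2}
\le CF(t)+CI(\eps)V_{t/2}.
\]
For small $\eps$, the locally bounded ratio $V_t/F(t)$ therefore satisfies
\[
V_t/F(t)\le C+\tfrac12V_{t/2}/F(t/2)
\]
for all large $t$, so it is bounded. Hence $V_t\asymp F(t)$, and
Proposition~\ref{doub} applies.

Along any sequence on which $F(t)/V_t\to L$, \eqref{local} shows that
$\pi_t\to Le^{-\gamma z}\,\dd(z^\kappa)$, where $\dd(z^0)$ means $\delta_0$.
This limit has mass $\rho$, so $L\,\Gamma(1+\kappa)\gamma^{-\kappa}=\rho$.
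This identifies both limits.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1}]
(i) Write $f_0(t)=p_0[0,1/t]$ and $f_1(t)=\nu[0,1/t]$. Suppose that one of
$F=f_0+A_tf_1$ and $f_0+f_1$ is regularly varying with index $-\kappa$. We
show that the other is too. We have $0\le\kappa\le1+\alpha$ and
$f_0(t)\le t^{-\kappa+o(1)}$, so Lemma~\ref{L1}(c) gives
$A_t\le t^{(1-\kappa)^++o(1)}$.

If $\kappa<1+\alpha$, then $(1-\kappa)^+-1-\alpha<-\kappa$, and both functions
are asymptotic to $f_0$. If $\kappa=1+\alpha$, then $A_t\to A\in(0,\infty)$.
In this case, regular variation of either function with index $-\kappa$ is
equivalent to $f_0(lt)-l^{-\kappa}f_0(t)=o(f_0(t)+f_1(t))$ for all $l>0$.

(ii) Here $A<\infty$ and $F(t)\sim\eta_1t^{-1-\alpha_0}/(1+\alpha_0)$, with
$\eta_1=\eta_0+A1_{\{\alpha_0=\alpha\}}>0$. By Theorem~\ref{T1}, $V$ is
integrable. Dominated convergence gives $A_t(z/t)\to A$ locally uniformly, so
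by \eqref{duh0},
$t^{\alpha_0}V_tp_t(z/t)\to\eta_1z^{\alpha_0}e^{-\gamma z}$ locally uniformly.
Now insert the asymptotics of $V_t$.
\end{proof}

\subsection{The two possible shapes}
Following \cite{BKR99}, we identify $P$ through its stability under
exponential tilting. The source can be neglected because we compare $d_t$ only
with $d_r$ for nearby times $r$.

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $P_t$ be the rescaled image of $d_t$, so that $P_t\to P$. Since $P$ is not
a point mass, $x_t\to0$ and $\sigma_t\to0$. For $s\ge0$, let $P^s$ be the
probability measure proportional to $e^{-sz}P(\dd z)$, whenever it exists, and
put
\[
D(s)=\|P^s-P\|=2\max_z\big(P^s(-\infty,z]-P(-\infty,z]\big).
\]
On its interval of definition $D$ is continuous. It is strictly increasing,
because $P^s(-\infty,z]$ is strictly increasing in $s$ when
$0<P(-\infty,z]<1$.

Fix $\eta\in(0,\frac14)$ such that all atoms of $P$ are smaller than $1-\eta$,
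and such that $\eta<D(1)$ if $P^1$ exists. Let
\[
t'=\min\{r>t:\ \|d_r-d_t\|=\eta\}.
\]
This is well defined for large $t$. Indeed, $r\mapsto d_r$ is norm continuous,
and $\liminf_{r\to\infty}\|d_r-d_t\|\ge1-d_t\{0\}>\eta$.

\emph{Step 1: comparison at nearby times.}
Take a sequence of pairs $(t,r)$ with $t\to\infty$, $t\le r\le t'$ and
$\gamma(r-t)\sigma_t\to s<\infty$. Let $Q_t$ be the image of $d_r$ under
$x\mapsto(x-x_t)/\sigma_t$. We claim that $P^s$ exists and that, along a
subsequence,
\begin{equation}\label{step}
Q_t\to P^s,\qquad\|d_r-d_t\|\to D(s),\qquad
\Big(\frac{\sigma_r}{\sigma_t},\frac{x_r-x_t}{\sigma_t}\Big)\to(\xi,\zeta),
\end{equation}
where $\xi>0$ and $P^s$ is the image of $P$ under $z\mapsto\xi z+\zeta$.

Let $W=[x_t-K\sigma_t,x_t+K\sigma_t]\cap[0,\delta]$, with $K$ large. On $W$ we
have $b_u'=-\gamma+o(1)$ uniformly in $u\ge t$. So for $u\in[t,r]$, the
function $G_{u,r}$ varies on $W$ by a bounded factor. Also $p_u(W)\ge\rho/2$,
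since $\|d_u-d_t\|\le\eta$. As $G_{u,r}p_u\le p_r$, it follows that
$G_{u,r}\le C_K$ on $W$. The source therefore contributes at most
$C_K(r-t)\nu(W)$ to $p_r(W)$ during $[t,r]$. This tends to zero, because
$\nu(W)=o(\sigma_t)$. Since also $q(W)\to0$, there are a subsequence and a
constant $w\ge0$ such that
\begin{equation}\label{tilt}
Q_t-we^{-sz}P_t\to0\quad\text{in total variation on compact sets.}
\end{equation}
The vague limit $we^{-sz}P$ of $Q_t$ has mass at least $1-\eta$, so $w>0$.

On the other hand, $Q_t$ is the image of $P_r$ under $z\mapsto\xi_tz+\zeta_t$,
where $(\xi_t,\zeta_t)$ is the pair in \eqref{step}. If $\xi_t\to0$ along a
subsequence, the vague limit would be carried by at most one point. If
$\xi_t\to\infty$, its mass would be at most the largest atom of $P$. If $\xi_t$
is bounded and $|\zeta_t|\to\infty$, it would be zero. All three are
impossible. So $(\xi_t,\zeta_t)$ has a limit point in
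$(0,\infty)\times\mathbb R$, and $we^{-sz}P$ is the corresponding affine image
of $P$. In particular it has mass one. Now \eqref{step} follows from
\eqref{tilt} and tightness.

\emph{Step 2: identification of $P$.}
By the choice of $\eta$, Step 1 cannot occur with $s=1$. Hence
$\gamma(t'-t)\sigma_t<1$ for large $t$. Taking $r=t'$ in Step 1, we find that
$\gamma(t'-t)\sigma_t$ converges to the unique solution $s$ of $D(s)=\eta$.

Letting $\eta$ vary, we see that $P^s$ is an increasing affine image of $P$ for
all $s$ in an interval $(0,s_1)$. These laws have finite moments and the same
skewness. With $\Lambda(s)=\log\int e^{-sz}P(\dd z)$, this says that
$\Lambda'''/(\Lambda'')^{3/2}$ is constant, so $(\Lambda'')^{-1/2}$ is affine
on $(0,s_1)$. Thus $\Lambda$ is quadratic, or equals $-\kappa\log|s-s_*|$ plus
an affine function, with $\kappa>0$ and $s_*\notin(0,s_1)$. In the first case
$P$ is Gaussian. In the second, after a fixed affine change of normalisation,
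$P$ is $\Gamma_{\kappa,1}$ or its mirror image.

\emph{Step 3: the scale in the second case.}
Fix $\eta$ and let $s=\lim\gamma(t'-t)\sigma_t>0$ in the new normalisation.
Starting from a large $t_0$, put $t_{n+1}=t_n'$. Norm continuity gives
$t_n\to\infty$. For the mirror image, \eqref{step} would give $s<1$ and
$\sigma_{t_{n+1}}/\sigma_{t_n}\to1/(1-s)>1$, contradicting $\sigma_t\to0$. So
$P=\Gamma_{\kappa,1}$, and \eqref{step} gives
\[
\sigma_{t_{n+1}}/\sigma_{t_n}\to1/(1+s),\qquad
x_{t_{n+1}}-x_{t_n}=o(\sigma_{t_n}).
\]
Summing the second relation and using $x_t\to0$, we get
$x_{t_n}=o(\sigma_{t_n})$. Moreover,
\[
\sigma_{t_{n+1}}^{-1}-\sigma_{t_n}^{-1}\sim s\,\sigma_{t_n}^{-1}
\sim\gamma(t_{n+1}-t_n),
\]
so $\gamma t_n\sigma_{t_n}\to1$ and $t_{n+1}/t_n\to1+s$. Finally, consider any
sequence of times $r\in[t_n,t_{n+1}]$ with $r/t_n\to1+v$. By Step 1, the image
of $d_r$ under $x\mapsto\gamma t_nx$ converges to $\Gamma_{\kappa,1+v}$. Hence
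$\pi_r\to\rho\Gamma_{\kappa,\gamma}$ as $r\to\infty$.
\end{proof}

\subsection{The condensate in total variation}
Assume (A4) and (H). Since $y(t)\ge1/t$, and since $\omega(Ky(t))$ is
nonincreasing, (H) implies
\begin{equation}\label{om}
\Omega(\eps):=\int_0^\eps\frac{\omega(x)}x\,\dd x
\xrightarrow[\eps\to0]{}0,\qquad
\omega(Ky(t))\log t\xrightarrow[t\to\infty]{}0.
\end{equation}
In particular $\omega(0+)=0$. Splitting at $x=2m$ shows that, for $m\le\eps$
and $v\ge0$,
\begin{equation}\label{ker}
\int_m^\eps e^{-\lambda v(x-m)}\omega(x)\,\dd x
\le\frac{C\omega(2m)}{1+v}+k_\eps(v),
\end{equation}
where $k_\eps(v)=\int_0^\eps e^{-\lambda vx/2}\omega(x)\,\dd x$ satisfies
$\int_0^\infty k_\eps\le C\Omega(\eps)$.

We follow the condensate through its median
\[
m_t=\min\{x:\ p_t[0,x]\ge\rho/2\}\qquad(t\ge T_\delta).
\]
We may take $T_\eps\ge T_\delta$. For $t\ge T_\eps$ we have $m_t\le\eps$ and
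$p_t[m_t,\eps]\ge\rho/3$. Since $G_{s,t}p_s\le p_t$, integrating \eqref{mono}
over $[0,m_s]$ gives $G_{s,t}(m_s)\le C$. Hence, for some $C_0\ge1$,
\begin{equation}\label{fw}
G_{s,t}(x)\le C_0\,e^{-\lambda(t-s)(x-m_s)}
\qquad(T_\delta\le s\le t,\ x\ge m_s).
\end{equation}

\begin{lemma}\label{front}
There is $K$ such that $m_t\le Ky(t)$ for all large $t$.
\end{lemma}

\begin{proof}
Let $y=y(t)$ and $\ell=Ky$. By \eqref{duh0}, \eqref{mono} and
Lemma~\ref{L1}(c), we have $G_{0,t}(y)\,(p_0+\nu)[0,y]\le C$. So
$G_{0,t}(y)\le Ce^{ty}$. Since $ty\ge1$, \eqref{mono} gives, for
$\lambda(K-1)>1$ and large $t$,
\begin{equation}\label{small}
G_{0,t}(\ell)\le Ce^{1-\lambda(K-1)}.
\end{equation}
Suppose that $r\in[T_\eps,t]$ satisfies
\begin{equation}\label{good}
G_{0,r}(\ell)\le G_{0,t}(\ell),\qquad
G_{u,r}(\ell)\le C_0\quad\text{for all }u\le r.
\end{equation}
Then \eqref{duh}, \eqref{mono} and \eqref{ker} give
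\[
p_r[\ell,\eps]\le Ce^{1-\lambda(K-1)}+C\omega(2\ell)\log(1+t)+C\Omega(\eps).
\]
Choose first $\eps$ small, then $K$ large, and then $t$ large. By \eqref{om},
the right side is then less than $\rho/3$. So \eqref{good} implies $m_r<\ell$.

Now let $s$ minimise $u\mapsto G_{0,u}(\ell)$ on $[0,t]$. As $G_{0,u}$ is
bounded below for $u\le T_\eps$, \eqref{small} forces $s>T_\eps$ if $K$ was
chosen large enough. By minimality, \eqref{good} holds for $r=s$, so
$m_s<\ell$. Minimality and \eqref{fw} then give
$G_{u,t}(\ell)\le G_{s,t}(\ell)\le C_0$ for all $u\le t$. Thus \eqref{good}
also holds for $r=t$, and $m_t<\ell$.
\end{proof}

We now split the source according to the side of the median on which it acts.
For $T_\delta\le r\le t$, put
\begin{align*}
a_{r,t}(x)&=\int_r^t1_{\{x<m_s\}}\frac{c_s(x)}{G_{r,s}(x)}\,\dd s,\\
R_{r,t}(\dd x)&=\Big(\int_r^t1_{\{x\ge m_s\}}G_{s,t}(x)c_s(x)\,\dd s\Big)
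\nu(\dd x).
\end{align*}
Then
\begin{equation}\label{split}
p_t=G_{r,t}(p_r+a_{r,t}\nu)+R_{r,t}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T3}]
\emph{Step 1: mass created to the right of the median.}
By \eqref{fw} and \eqref{ker},
\[
R_{r,t}[0,\eps]\le C\int_{T_\delta}^t\frac{\omega(2m_s)}{1+t-s}\,\dd s
+C\Omega(\eps).
\]
The integral over $s\le t/2$ tends to zero, since $\omega(2m_s)\to0$. By
Lemma~\ref{front}, the rest is at most $\omega(2Ky(t/2))\log(1+t)$, which tends
to zero by \eqref{om}. Hence
\begin{equation}\label{R}
\limsup_{t\to\infty}\ \sup_{T_\delta\le r\le t}R_{r,t}[0,\eps]
\le C\Omega(\eps).
\end{equation}

\emph{Step 2: a lower bound at the median.}
Put $E_{r,s}=1/G_{r,s}(m_s)$. By \eqref{mono},
\begin{equation}\label{bw}
1/G_{r,s}(x)\le CE_{r,s}\,e^{-\lambda(s-r)(m_s-x)}\qquad(x<m_s).
\end{equation}
Fix a small $\eps$. By \eqref{R}, there is $T\ge T_\eps$ such that the first
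term in \eqref{split} gives mass at least $\rho/6$ to $[m_t,\eps]$ whenever
$T\le r\le t$. Using \eqref{mono} and \eqref{bw}, we deduce
\begin{equation}\label{key}
E_{r,t}\le C\int_{[m_t,\eps]}e^{-\lambda(t-r)(x-m_t)}
\Big(p_r(\dd x)+\Big(\int_r^tE_{r,s}\,\dd s\Big)\omega(x)\,\dd x\Big).
\end{equation}
The right side is at most $C+C\omega(\eps)\sup_{r\le s\le t}E_{r,s}$. We may
assume that $\eps$ was chosen with $C\omega(\eps)\le\frac12$. As $E$ is locally
bounded, it follows that $E_{r,t}\le C$ for all $T\le r\le t$.

\emph{Step 3: mass still to be created to the left of the median.}
By \eqref{bw}, Step 2 and Lemma~\ref{front}, for large $t$,
\begin{align*}
\int a_{t,\infty}\,\dd\nu
&\le C\int_t^\infty\frac{\omega(m_s)}{1+s-t}\,\dd s\\
&\le C\omega(Ky(t))\log(1+t)+C\int_{2t}^\infty\omega(Ky(s))\,\frac{\dd s}s.
\end{align*}
This tends to zero by \eqref{om} and (H). Define
\[
a(x)=A_T(x)+\frac{a_{T,\infty}(x)}{G_{0,T}(x)},\qquad\mu=p_0+a\nu.
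\]
Since $a_{T,\infty}=a_{T,t}+a_{t,\infty}/G_{T,t}$, the measure $\mu$ is finite,
and \eqref{split} becomes
\[
p_t-G_{0,t}\,\mu=R_{T,t}-a_{t,\infty}\,\nu.
\]
So for any $\eps'>0$, the interval $[0,\eps']$ contributes at most
$C\Omega(\eps')+q[0,\eps']+o(1)$ to the norm in \eqref{profile}. The rest
contributes $o(1)$, by Lemma~\ref{L1}(a). Letting $\eps'\downarrow0$ proves
\eqref{profile}.

\emph{Step 4: the constant weight.}
Let $p_0\le C\omega\,\dd x$. Then also $p_T\le C\omega\,\dd x$, and
\eqref{key} and \eqref{ker} give
\[
E_{T,t}\le C\Big(\frac{\omega(2m_t)}{1+t-T}+k_\eps(t-T)\Big)
\Big(1+\int_T^tE_{T,s}\,\dd s\Big).
\]
The first bracket is integrable in $t$, by Lemma~\ref{front} and (H).
Gronwall's lemma gives $\int_T^\infty E_{T,s}\,\dd s<\infty$. Also $m_s>0$,
since $p_s\{0\}=0$. By \eqref{bw} and dominated convergence,
\[
\lim_{x\downarrow0}a(x)=\int_0^\infty V_sc_s(0)\,\dd s=A\in(0,\infty).
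\]
The measures $G_{0,t}\mu$ have bounded mass, and $G_{0,t}\to0$ uniformly away
from the origin. Hence $\|G_{0,t}(a-A)\nu\|\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
Since $g$ is convex and $g(0+)=\infty$, we have $g'(0+)=-\infty$, and we may
assume $g'<0$. As $g''$ is unbounded and $\sigma'\to0$, we get
$\sigma(x)=o(x)$ and
\begin{equation}\label{sn}
\sigma(x+z\sigma(x))/\sigma(x)\to1\quad\text{as $x\downarrow0$, locally
uniformly in }z.
\end{equation}
The first property says that $x^2g''(x)\to\infty$, so
$e^{-g(x)}\le Cx^{N+2}$. Also
\[
(p_0+\nu)[0,x]\ge C^{-1}xe^{-g(x/2)}\ge\exp(-\exp(x^{-N-1}))
\]
for small $x$. So \eqref{dexp} holds, and Theorem~\ref{T3} applies with
$\mu=p_0+A\nu$.

Enlarge $T_0$ so that the Lipschitz bound holds for $t\ge T_0$, and put
$h_t=g-\int_{T_0}^tb_s\,\dd s$. The density of $G_{0,t}\mu$ is
$\varphi e^{-h_t}$, where $\varphi$ does not depend on $t$ and
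$\varphi(0+)\in(0,\infty)$. For small $\delta$, $\varphi$ is bounded above and
below. Since $G_{0,t}\mu\to\rho\delta_0$, it follows that $d_t$ is within
$o(1)$ of the probability measure proportional to $e^{-h_t(x)}\dd x$. It
remains to apply Laplace's method.

Write $h_t'=g'+S_t$. Then $\lambda(t-T_0)\le S_t\le2\gamma t$, and $S_t$ has
Lipschitz constant $O(t)$. The interval $J_t=\{x:\ |g'(x)|\ge\lambda t/2\}$
shrinks to the origin. On $J_t$ we have $t=o(g'')$ uniformly, by \eqref{gcond},
so $h_t'$ is strictly increasing there. Outside $J_t$ we have
$h_t'\ge\lambda t/3$ for large $t$. Thus $h_t'$ has a unique zero $x_t$. It
lies in $J_t$, so $t\sigma_t^2\to0$, and $-g'(x_t)=S_t(x_t)\sim\gamma t$. By
\eqref{sn}, for every $K$,
\[
|g'(x_t)|\,\sigma_t\ge\sigma_t\int_{x_t}^{x_t+K\sigma_t}\sigma(x)^{-2}\,\dd x
\to K.
\]
Hence $t\sigma_t\to\infty$.

Let $\psi_t(z)=h_t(x_t+\sigma_tz)-h_t(x_t)$. By \eqref{sn} and
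$t\sigma_t^2\to0$, we have $\psi_t'(z)\to z$ and $\psi_t(z)\to z^2/2$ locally
uniformly. The monotonicity of $h_t'$ on $J_t$, its lower bound outside $J_t$,
and $t\sigma_t\to\infty$ then give $\psi_t(z)\ge(|z|-1)/2$ on the whole domain
of $\psi_t$, for large $t$. By dominated convergence, $e^{-\psi_t}$, extended
by zero, converges to $e^{-z^2/2}$ in $L^1(\mathbb R)$.
\end{proof}

\section{Appendix: proof of Propositions \ref{conv} and \ref{sharp}}

Here measures are taken on all of $[0,1)$. We use a renewal equation, as
\cite{K78,DM13} do in discrete time. Put $\tilde\beta=\beta/(1-\beta)$ and
\[
\tau=\tau(t)=(1-\beta)\int_0^t\frac{\dd s}{w_s}\ge(1-\beta)t,\qquad
Z(\tau)=V_tw_t.
\]
Then $G_{0,t}(x)=e^{-\tau x}/V_t$, and \eqref{duh} becomes
\begin{equation}\label{kd}
V_tp_t(\dd x)=e^{-\tau x}p_0(\dd x)
+\tilde\beta\Big(\int_0^\tau Z(\tau-v)e^{-vx}\,\dd v\Big)u(\dd x).
\end{equation}
Let $\chi(\dd x)=\tilde\beta(1-x)u(\dd x)$. Integrating \eqref{kd} against
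$1-x$ gives $Z=f+k*Z$, where
\[
f(\tau)=\int(1-x)e^{-\tau x}p_0(\dd x),\qquad
k(\tau)=\int e^{-\tau x}\chi(\dd x).
\]
The condition $\rho>0$ means that $\int_0^\infty k=\int\chi(\dd x)/x<1$. In
particular, $Z$ is bounded.

\begin{proof}[Proof of Proposition~\ref{conv}]
The operator $H\phi=x\phi-\int\phi\,\dd\chi$ on $L^2(\chi)$ is bounded and
self-adjoint, and it is nonnegative by the Cauchy--Schwarz inequality. By the
spectral theorem, $U(\tau)=\langle e^{-\tau H}1,1\rangle$ is the Laplace
transform of a finite measure on $[0,1]$. The same is true of $f$. So for every
$\eps>0$,
\begin{equation}\label{cm}
0\le-\phi'(\tau)\le\eps\phi(\tau)+Ce^{-\eps\tau}\qquad(\phi=f,U).
\end{equation}
Variation of constants gives $U=k+k*U$, and hence $Z=f+f*U$. Since $0$ lies in
the support of $u$, the function $k$ decays more slowly than any exponential.
So do $U\ge k$ and $Z$. By \eqref{cm}, $U'/U\to0$.

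Splitting the convolution at $\tau/2$ and differentiating, we get
\[
Z'(\tau)=f'(\tau)+f(\tfrac\tau2)U(\tfrac\tau2)
+\int_0^{\tau/2}\big(f'(\tau-v)U(v)+U'(\tau-v)f(v)\big)\,\dd v.
\]
The product $f(\frac\tau2)U(\frac\tau2)$ is $o(Z(\tau))$, because for every $L$,
\[
Z(\tau)\ge\int_0^Lf(\tfrac\tau2-v)U(\tfrac\tau2+v)\,\dd v
\ge(L-o(1))f(\tfrac\tau2)U(\tfrac\tau2).
\]
By \eqref{cm}, the other terms have modulus at most
$\eps Z(\tau)+C(1+\tau)e^{-\eps\tau/2}$ in total. Thus $Z'/Z\to0$.

Consequently $Z(\tau-v)/Z(\tau)$ tends to $1$ for fixed $v$, and is at most
$C_\eps e^{\eps v/2}$. Dividing \eqref{kd} by $Z(\tau)$, we find that
$p_t/w_t\to\tilde\beta u(\dd x)/x$ in total variation on each $[\eps,1)$. Since
$p_t$ is a probability measure,
\[
\frac1{w_t}=1+\int x\,\frac{p_t(\dd x)}{w_t},
\]
and $[0,\eps)$ contributes at most $\eps/(1-\eps)$ to the integral. Hence
$1/w_t\to1+\tilde\beta$, that is, $w_t\to1-\beta$. This gives (A1), and
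(A2)--(A4) follow with $b_\infty(x)=-x$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{sharp}]
For a large constant $M$, put
\[
z_1=\tfrac14,\qquad L_n=\exp(Mz_n^{-\alpha}),\qquad z_{n+1}=\exp(-L_n^3).
\]
Let $u=p_0$ have density proportional to $x^\alpha$ on $\bigcup_n[z_n,2z_n]$,
and zero elsewhere. The normalising constant is bounded above and below in
terms of $\alpha$ alone. So we can fix $\beta$, independently of $M$, such that
$\rho>0$. For $2z_{n+1}\le x\le2z_n$ we have
$u[0,x]\ge z_{n+1}^{1+\alpha}/C$, which gives the required lower bound.

There is $c_*>0$, independent of $M$ and $n$, such that
\[
e^{z_nv}\min\{f(v),k(v)\}\ge c_*z_n^\alpha\int_0^{z_n}e^{-vx}\,\dd x
\ge\frac{c_*z_n^\alpha}{v+1/z_n}.
\]
The integral of the right side over $[0,L_n]$ tends to $c_*M$. Choose
$M\ge3/c_*$. For large $n$, the function $Y(\tau)=e^{z_n\tau}Z(\tau)$ then
satisfies
\[
Y\ge L_n^{-2}\ \text{ on }[0,L_n],\qquad
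Y(\tau)\ge2\min_{[\tau-L_n,\tau]}Y\ \text{ for }\tau\ge L_n.
\]
As $Y>0$, its minimum over any $[0,\tau]$ cannot be attained beyond $L_n$. So
$Y\ge L_n^{-2}$ everywhere, and by induction $Y\ge2^jL_n^{-2}$ on
$[jL_n,\infty)$. In particular $Y(L_n^2)\to\infty$.

Define $t_n$ by $\tau(t_n)=L_n^2$. Since $V_t\ge Z(\tau(t))$, we have
$G_{0,t_n}\le1/Y(L_n^2)$ on $[z_n,\delta]$. Thus
$(G_{0,t_n}\mu)[z_n,\delta]\to0$ for every finite measure $\mu$. On the other
hand, $V_{t_n}\ge e^{-L_n^2}$, so \eqref{kd} gives
\[
p_{t_n}[0,z_n)\le CL_n^2\,e^{L_n^2}\,u[0,z_n)
\le CL_n^2\,e^{L_n^2-L_n^3}\to0.
\]
Hence $(p_{t_n}-q)[z_n,\delta]\to\rho$, and \eqref{profile} fails.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BKR93} A.~A. Balkema, C. Kl\"uppelberg and S.~I. Resnick,
Densities with Gaussian tails,
\emph{Proc. London Math. Soc.} (3) 66 (1993), 568--588.

\bibitem{BKR99} A.~A. Balkema, C. Kl\"uppelberg and S.~I. Resnick,
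Limit laws for exponential families, \emph{Bernoulli} 5 (1999), 951--968.

\bibitem{BDM} V. Betz, S. Dereich and P. M\"orters,
The shape of the emerging condensate in effective models of condensation,
arXiv:1711.08355.

\bibitem{BGT} N.~H. Bingham, C.~M. Goldie and J.~L. Teugels,
\emph{Regular Variation}, Cambridge University Press, 1987.

\bibitem{BSP} E. Buffet, P. de Smedt and J.~V. Pul\'e,
On the dynamics of Bose--Einstein condensation,
\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 1 (1984), 413--451.

\bibitem{CG} B. Cloez and P. Gabriel,
Fast, slow convergence, and concentration in the house of cards
replicator-mutator model, arXiv:2203.07924.

\bibitem{DMM} S. Dereich, C. Mailler and P. M\"orters,
Nonextensive condensation in reinforced branching processes,
\emph{Ann. Appl. Probab.} 27 (2017), 2539--2568.

\bibitem{DM13} S. Dereich and P. M\"orters,
Emergence of condensation in Kingman's model of selection and mutation,
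\emph{Acta Appl. Math.} 127 (2013), 17--26.

\bibitem{EM01} M. Escobedo and S. Mischler,
On a quantum Boltzmann equation for a gas of photons,
\emph{J. Math. Pures Appl.} 80 (2001), 471--515.

\bibitem{EMV04} M. Escobedo, S. Mischler and J.~J.~L. Vel\'azquez,
Asymptotic description of Dirac mass formation in kinetic equations for
quantum particles, \emph{J. Differential Equations} 202 (2004), 208--230.

\bibitem{K78} J.~F.~C. Kingman,
A simple model for the balance between selection and mutation,
\emph{J. Appl. Probab.} 15 (1978), 1--12.

\bibitem{PK08} S.-C. Park and J. Krug,
Evolution in random fitness landscapes: the infinite sites model,
arXiv:0711.1989.

\bibitem{PKM} S.-C. Park, J. Krug and P. M\"orters,
Branching with selection and mutation II: Mutant fitness of Gumbel type,
arXiv:2502.14774.

\bibitem{SY} M. Smerlak and A. Youssef,
Limiting fitness distributions in evolutionary dynamics, arXiv:1511.00296.

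\end{thebibliography}

\end{document}
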